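\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={16.5cm,22cm},centering]{geometry}
\usepackage[colorlinks,citecolor=black,urlcolor=black,linkcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}

\newcommand{\Xd}{\mathbb X}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Lc}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\dist}{\operatorname{dist}}
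\newcommand{\ddr}{\mathrm d}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step} #1.}

\title[Mean-field approximation up to the collisional timescale]{Mean-field approximation and conditional chaos\\ up to the collisional timescale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ classical particles with smooth mean-field interactions of arbitrary strength, coupled to a Langevin thermostat whose intensity may be any negative power of $N$. Kinetic theory predicts that such a system is collisionless until times of order $N$, whereas general mean-field estimates stop at $\log N$. We prove that, conditionally on a suitable random force field, the trajectories on $[0,T]$ are those of independent test particles, up to an entropy $O(TN^{-1}\log^qN)$ per particle, provided that speeds have Gaussian tails. No stability is assumed. We deduce that for $t\ll N/\log^qN$ the system obeys all the Casimir constraints of the Vlasov equation and that energetically stable steady states persist. Near monotone steady states with positive-definite interactions, the energy of a tagged particle diffuses at most at the Lenard--Balescu rate, up to logarithms. The results are unconditional for relativistic particles, for regularized vortices, and for a Newtonian plasma at thermal equilibrium. For Newtonian particles far from equilibrium, they are unconditional up to time $N^{2/3-o(1)}$. The proof rests on a bound for the rate at which the force field reveals information about the particles.
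\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\noindent\textbf{MSC-class:} Primary 82C22; Secondary 35Q83, 60K35, 82C40, 94A17.

\section{Introduction}

\subsection{General overview}
Let $\T^d=(\R/2\pi\Z)^d$ and $\Xd=\T^d\times\R^d$, $d\ge1$. We study particles $Z^i=(X^i,V^i)\in\Xd$, $1\le i\le N$, that evolve according to
\begin{equation}\label{eq:sys}
\left\{\begin{array}{l}
\ddr X^i_t=\nabla h(V^i_t)\,\ddr t,\\[1mm]
\ddr V^i_t=\frac1N\sum_{j=1}^NK(X^i_t,X^j_t)\,\ddr t-\nu\beta\nabla h(V^i_t)\,\ddr t+\sqrt{2\nu}\,\ddr B^i_t.
\end{array}\right.
\end{equation}
The initial data are independent with common law $\mu_\circ\in\Pc(\Xd)$, the $B^i$ are independent Brownian motions, $\beta>0$ is fixed, and $\nu\in(0,1]$ is the intensity of the thermostat. The kinetic energy is Newtonian or relativistic, according to the value of a speed limit $c\in[1,\infty]$:
\[h(v)=\tfrac12|v|^2\quad\text{if $c=\infty$},\qquad h(v)=c^2\big(\sqrt{1+|v|^2/c^2}-1\big)\quad\text{if $c<\infty$}.\]
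The force kernel $K:\T^{2d}\to\R^d$ has arbitrary size and is of Gevrey class: for some $s\ge1$,
\begin{equation}\label{eq:gevrey}
\|\nabla^nK\|_{L^\infty}\le C_K^{n+1}(n!)^s,\qquad n\ge0.
\end{equation}
Kernels that are only $C^\infty$ are covered by Remark~\ref{rem:smooth}. We speak of the \emph{Hamiltonian case} when $K(x,y)=-\nabla A(x)-\nabla W(x-y)$ with $A,W$ smooth and $W$ even. The energy of $\mu\in\Pc(\Xd)$ is then
\[\Ec(\mu):=\int_\Xd\big(h(v)+A(x)\big)\,\ddr\mu+\frac12\iint_{\Xd^2}W(x-x')\,\ddr\mu\,\ddr\mu.\]
We write $\mu^N_t:=\frac1N\sum_i\delta_{Z^i_t}$ for the empirical measure and $F^{N,m}_t$ for the law of $(Z^1_t,\ldots,Z^m_t)$.

The regime of interest is that of an almost conservative system,
\begin{equation}\label{eq:regime}
N^{-p_0}\le\nu\le N^{-1},\qquad\text{with $p_0$ fixed but arbitrarily large.}
\end{equation}
On times $t\ll N$ the thermostat then exchanges a negligible energy per particle, and any relaxation has to come from the interactions.

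\subsubsection{Propagation of chaos}
As $N\uparrow\infty$, the empirical measure follows the Vlasov equation
\begin{equation}\label{eq:vlasov}
\partial_t\mu+\nabla h\cdot\nabla_x\mu+(K\ast\mu)\cdot\nabla_v\mu=\nu\Div_v(\nabla_v\mu+\beta\mu\nabla h),
\end{equation}
where $K\ast\mu(x):=\int K(x,y)\,\mu(\ddr y,\ddr w)$. The classical estimates~\cite{BH,Dob,Sz} have an error $e^{Ct}N^{-1/2}$, so they are limited to $t\lesssim\log N$. For $\nu=0$ this limitation is real near unstable equilibria~\cite{HKN}. Near energetically stable ones, Caglioti and Rousset~\cite{CR1,CR2} reached algebraic times, of order $N^{1/8}$.

For fixed $\nu>0$ and weak interactions, the picture is essentially complete. Bernou and Duerinckx~\cite{BD} prove chaos uniformly in time, Gibbs relaxation uniformly in $N$, and a cross estimate combining the two. Their argument uses the spectral gap of the thermostat, which closes as $\nu\downarrow0$. As they recall, finite-$N$ corrections are expected to play a different role in conservative systems, where they should be the very cause of relaxation.

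\subsubsection{Relaxation to equilibrium}
For conservative systems, kinetic theory~\cite{Cha,Len,Bal,LyB} makes two predictions; see~\cite{CDR} for a review.
\begin{enumerate}[(P1)]
\item For $t\ll N$ the system is \emph{collisionless}. The phase-space density may be stirred, even chaotically, but it cannot be compressed. Stable steady states of the Vlasov equation persist, and in such a state the energy of a given particle changes only by $O(\sqrt{t/N})$.
\item For $t\sim N$ the system drifts towards thermal equilibrium according to the Lenard--Balescu equation.
\end{enumerate}
For the full system, the rigorous literature is confined to much shorter times. The Lenard--Balescu correction was identified for $t\lesssim N^r$ with $r$ small in~\cite{D21,DSR}. In~\cite{DSR} one has $r<\frac1{18}$, and the method could at best give $r<\frac14$. Times $t\sim N$ were reached for a tagged particle in two simplified models: a truncated hierarchy with a velocity diffusion of order $N^{-1}$~\cite{DLB}, and a background of particles that do not interact with one another~\cite{BLB}. The present paper is about (P1), for the full system~\eqref{eq:sys}.

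\subsubsection{Conditional chaos}
Beyond logarithmic times, $\mu^N_t$ need not stay close to any deterministic solution of~\eqref{eq:vlasov}. We show that the other half of the mean-field picture survives: the particles still move \emph{independently in a common force field}, which is now random.

For a deterministic field $u:[0,T]\times\T^d\to\R^d$, let $P_u$ be the law on $C([0,T];\Xd)$ of the \emph{test particle}
\begin{equation}\label{eq:test}
\ddr X_t=\nabla h(V_t)\,\ddr t,\qquad\ddr V_t=u_t(X_t)\,\ddr t-\nu\beta\nabla h(V_t)\,\ddr t+\sqrt{2\nu}\,\ddr B_t,\qquad(X_0,V_0)\sim\mu_\circ.
\end{equation}
The true force $E_t:=K\ast\mu^N_t$ is smooth in space and, up to the effect of the noise, in time. We can therefore describe it to the precision $\sqrt{\nu/N}$, in a non-anticipative way, with a number of bits per unit time that is a power of $\log(N/\nu)$. Conditioning on this description $\bar E$ costs that many bits. The remaining error $E-\bar E$ is small enough to be hidden in the noise. Both costs are additive in time, and they are shared among $N$ particles. Since we never compare two solutions of the nonlinear dynamics, no exponential factor appears.

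Several ideas behind this argument come from elsewhere. For static Gibbs measures, an effective field of low complexity is known to yield an approximate mixture of products~\cite{CD,El,Au}. In physics, a feedback controller can compress phase space only by the amount of information it acquires~\cite{TL,SU}, and the rate of stochastic cooling of a beam is limited by the bandwidth divided by $N$~\cite{vdM}. Computing path entropies of mean-field systems by Girsanov's theorem is standard, see e.g.~\cite{La}. To our knowledge, these ideas have not previously been used to reach the collisional timescale.

\subsubsection{Overview of main results}
In the regime~\eqref{eq:regime}, and as long as speeds have Gaussian tails, we obtain the following for $t\ll N/\log^qN$.
\begin{enumerate}[---]
\item \emph{Conditional propagation of chaos} holds on path space, for arbitrary data and interaction strength (Theorem~\ref{th:chaos}).
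\item \emph{No collisional relaxation takes place.} The empirical measure satisfies all the constraints that the Vlasov equation inherits from the energy and from Liouville's theorem (Theorem~\ref{th:casimir}).
\item \emph{Ordinary propagation of chaos} holds near monotone steady states with positive-definite interactions. The energy of a tagged particle has mean-square variation $O((1+t)N^{-1}\log^qN)$ (Theorem~\ref{th:stable}).
\end{enumerate}
Up to logarithms, the time range and the diffusive bound are those predicted by Lenard--Balescu theory.

We stress three limitations. We do not prove (P2), so the optimality of the time range remains a prediction. The range $N/\log^qN$ requires $\nu>0$, and for $\nu=0$ we only reach a small power of $N$. Finally, for Newtonian particles far from equilibrium, our a priori bound on speeds only gives the unconditional range $N^{2/3-o(1)}$.

\subsection{Main results}
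Throughout, $N\ge3$. We measure the speed of a typical particle by
\[S_{T,p}:=\sup_{0\le t\le T}\E\big[(1+|\nabla h(V^1_t)|)^p\big]^{\frac1p},\qquad S_T:=\sup_{p\ge2}p^{-\frac12}S_{T,p},\]
and our small parameter is
\begin{equation}\label{eq:eps}
\e:=\frac{(1+T)\,S_T}N\,\log^q\Big(\frac N\nu\Big),\qquad q:=(2d+7)(1+s).
\end{equation}
A random field $\bar E:[0,T]\times\T^d\to\R^d$ is called a \emph{code} if
\begin{enumerate}[---]
\item it takes countably many values, each of which is bounded together with all its space derivatives;
\item it is a progressively measurable functional of $(\mu^N_t)_{0\le t\le T}$.
\end{enumerate}

\begin{theor}[Conditional propagation of chaos]\label{th:chaos}
Let $K$ satisfy~\eqref{eq:gevrey}, let $\mu_\circ\in\Pc(\Xd)$, $\nu\in(0,1]$, $c\in[1,\infty]$, and let $T>0$ be such that $S_T<\infty$. There is a code $\bar E$ with the following properties, where $C$ depends only on $d,\beta,s,C_K$.
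\begin{enumerate}[(i)]
\item \emph{Independence:} for all $1\le m\le N$,
\begin{equation}\label{eq:chaos}
\E\Big[H\Big(\Law\big((Z^1,\ldots,Z^m)_{[0,T]}\,\big|\,\bar E\big)\,\Big|\,P_{\bar E}^{\otimes m}\Big)\Big]\le Cm\e.
\end{equation}
\item \emph{Self-consistency:} let $f_t$ be the marginal of $P_{\bar E}$ at time $t$. For all $t\le T$ and all measurable $\varphi:\Xd\to[-1,1]$,
\begin{gather}
\E\|\bar E_t-K\ast\mu^N_t\|_{L^\infty}^2\le C\tfrac\nu N\log^q(\tfrac N\nu),\label{eq:close}\\
\E|\langle\mu^N_t-f_t,\varphi\rangle|^2+\E\|\bar E_t-K\ast f_t\|_{L^\infty}^2\le C\e.\label{eq:selfc}
\end{gather}
\end{enumerate}
\end{theor}

Thus $f$ starts from $\mu_\circ$, solves~\eqref{eq:vlasov} up to a residual force of size $\sqrt\e$, and shadows the empirical measure. The dependence on the noise is logarithmic: even $\nu=\exp(-N^\theta)$ only costs a factor $O(N^{q\theta})$. The factor $S_T$ accounts for the fact that fast particles create rapidly varying fields. It is controlled as follows, where $W=\sum_k\hat W_ke^{ik\cdot x}$.

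\begin{prop}[Speeds]\label{prop:speed}$ $
\begin{enumerate}[(i)]
\item \emph{Relativistic particles:} if $c<\infty$, then $S_T\le1+c$ for all $K$ and $\mu_\circ$.
\item \emph{Newtonian plasma at equilibrium:} in the Hamiltonian case with $c=\infty$, $A=0$, $\hat W_k\ge0$ for $k\ne0$, and $\mu_\circ\propto e^{-\beta|v|^2/2}$, we have $S_T\lesssim1$.
\item \emph{General Newtonian particles:} in the Hamiltonian case with $c=\infty$, if $\int e^{a|v|^2}\ddr\mu_\circ<\infty$ for some $a>0$ and if $\nu T\le1$, we have $S_T\lesssim(1+T)^{1/2}$.
\end{enumerate}
Hence, in the regime~\eqref{eq:regime}, we have $\e+\nu T\to0$ for $T\ll N/\log^qN$ in cases~(i) and~(ii), and for $T\ll(N/\log^qN)^{2/3}$ in case~(iii).
\end{prop}

We now come to relaxation. For probability densities on $\Xd$, write $g\prec\mu_\circ$ if $\int(g-\lambda)_+\le\int(\mu_\circ-\lambda)_+$ for all $\lambda\ge0$. This is the mixing order of collisionless dynamics~\cite{THL}: no convex Casimir functional has increased. Define the set of accessible states
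\[\Ac(\mu_\circ):=\big\{g:\ g\prec\mu_\circ,\ \Ec(g)\le\Ec(\mu_\circ)\big\},\]
and let $\Ac_\circ(\mu_\circ)$ be its connected component containing $\mu_\circ$ for the weak topology. We metrize that topology by the bounded-Lipschitz distance.

\begin{theor}[Absence of collisional relaxation]\label{th:casimir}
Consider the Hamiltonian case with~\eqref{eq:gevrey}. Fix $c$ and a probability density $\mu_\circ$ with finite energy. If $\nu=\nu_N$ and $T=T_N$ satisfy $\e+\nu T\to0$ as $N\uparrow\infty$, then
\begin{equation}\label{eq:casimir}
\sup_{0\le t\le T}\dist\big(\mu^N_t,\Ac_\circ(\mu_\circ)\big)\to0\qquad\text{in probability.}
\end{equation}
In particular, if $\mu_\circ$ is a strict local minimizer of $\Ec$ on $\{g:g\prec\mu_\circ\}$, then $\mu^N_t\to\mu_\circ$ in probability, uniformly on $[0,T]$.
\end{theor}

For monotone steady states with positive-definite interactions, we obtain rates, and we can also follow a single particle. Let $e_\circ(x,v):=h(v)+A(x)+W\ast\mu_\circ(x)$ be the one-particle energy. We assume that, for some $\beta_\circ>0$,
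\begin{equation}\label{eq:monotone}
\mu_\circ=\Theta(e_\circ),\qquad\text{where $a\mapsto e^{\beta_\circ a}\Theta(a)\in[0,\infty)$ is nonincreasing on $[\min e_\circ,\infty)$.}
\end{equation}

\begin{theor}[Mean-field limit up to the collisional timescale]\label{th:stable}
Consider the Hamiltonian case with~\eqref{eq:gevrey} and $\hat W_k\ge0$ for $k\ne0$. Let $\mu_\circ$ satisfy~\eqref{eq:monotone} and let $\nu T\le1$.
\begin{enumerate}[(i)]
\item \emph{Diffusive bound:} for all $t\le T$, the increment $\Delta_t:=e_\circ(Z^1_t)-e_\circ(Z^1_0)$ satisfies
\begin{equation}\label{eq:diff}
\E\big[|\Delta_t|^2\wedge|\Delta_t|\big]\lesssim\e+\nu T.
\end{equation}
\item \emph{Propagation of chaos:} assume also that there is a function $\ell\ge0$ with $\int\ell(e_\circ)^2\mu_\circ<\infty$ and
\begin{equation}\label{eq:ell}
\Theta(a)-\Theta(a')\le\ell(a)\,\Theta(a)\,\big((a'-a)\wedge1\big),\qquad a'>a\ge\min e_\circ.
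\end{equation}
Then, for all $t\le T$ and $1\le m\le N$,
\begin{equation}\label{eq:poc}
\|F^{N,m}_t-\mu_\circ^{\otimes m}\|_{L^1}\lesssim m\,(\e+\nu T)^{\frac12}.
\end{equation}
\end{enumerate}
\end{theor}

\begin{rem}[Smooth kernels]\label{rem:smooth}
If $K$ is only $C^\infty$, then for every $\theta>0$ there is $p<\infty$ such that the three theorems hold with $\log^q(N/\nu)$ replaced by $C_\theta(N/\nu)^\theta$ and with $S_T$ replaced by $S_{T,p}$. In particular, Newtonian particles in the regime~\eqref{eq:regime} are collisionless up to time $N^{1-\theta'}$, for every $\theta'>0$, as long as the moments of the one-particle velocity distribution stay bounded.
\end{rem}

\subsection{Extension 1: vortex dynamics}
The method also applies to first-order systems. On $\Xd=\T^2$, consider the regularized vortices
\begin{equation}\label{eq:vortex}
\ddr X^i_t=\tfrac1N\textstyle\sum_{j=1}^NK(X^i_t,X^j_t)\,\ddr t+\sqrt{2\nu}\,\ddr B^i_t,\qquad K(x,y)=\nabla^\bot A(x)+\nabla^\bot W(x-y),
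\end{equation}
with $W$ even. Test particles now solve $\ddr X_t=u_t(X_t)\,\ddr t+\sqrt{2\nu}\,\ddr B_t$, and $\Ec$ is defined with $h=0$.

\begin{theor}\label{th:vortex}
Under~\eqref{eq:gevrey}, Theorems~\ref{th:chaos} and~\ref{th:casimir} hold for~\eqref{eq:vortex} with $S_T=1$, with a divergence-free code, and with the equality $\Ec(g)=\Ec(\mu_\circ)$ in the definition of $\Ac(\mu_\circ)$. In particular, in the regime~\eqref{eq:regime}, if $\mu_\circ$ is a strict local maximizer or minimizer of $\Ec$ on $\{g:g\prec\mu_\circ\}$, it persists for $t\ll N/\log^qN$.
\end{theor}

\subsection{Extension 2: no noise, or no regularity}
Either of our two standing assumptions can be removed at the price of a shorter time range. We first remove the noise. The following goes beyond logarithmic times without any stability assumption.

\begin{theor}\label{th:det}
Consider the Hamiltonian case with~\eqref{eq:gevrey} and $\nu=0$. Let $\mu_\circ$ be a probability density with $\int e^{a|v|^2}\mu_\circ<\infty$ for some $a>0$. Then~\eqref{eq:casimir} holds with $T=N^{1/(q+2)}$.
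\end{theor}

For merely bounded forces, as in~\cite{BD}, an elementary argument gives conditional chaos with $\nu^{-1}$ in place of the logarithm. Together with the condition $\nu T\ll1$, this covers $T\ll N^{1/2}$ for $\nu=N^{-1/2}$.

\begin{prop}\label{prop:rough}
Let $K$ be bounded and measurable and let $N$ be even. Let $\mathcal G$ be the $\sigma$-algebra generated by $(Z^j_{[0,T]})_{j>N/2}$, and set $\tilde E_t:=\frac2N\sum_{j>N/2}K(\cdot,X^j_t)$. Then, for $1\le m\le N/2$,
\[\E\Big[H\Big(\Law\big((Z^1,\ldots,Z^m)_{[0,T]}\,\big|\,\mathcal G\big)\,\Big|\,P_{\tilde E}^{\otimes m}\Big)\Big]\lesssim\frac{mT}{N\nu}\sup|K|^2.\]
\end{prop}

\subsection{Examples}
We place ourselves in the regime~\eqref{eq:regime}.
\begin{enumerate}[(a)]
\item \emph{Mollified Coulomb plasma.} Let $A=0$ and let $W$ be any positive multiple of the periodic Coulomb potential convolved with a Gaussian. Conditions~\eqref{eq:monotone} and~\eqref{eq:ell} hold for the homogeneous Maxwellian and Fermi--Dirac distributions, and for the polytropes $\mu_\circ\propto(a_*-h)_+^p$ with $p\ge2$. For $c<\infty$ and $t\le N$ we get
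\[\|F^{N,m}_t-\mu_\circ^{\otimes m}\|_{L^1}\lesssim m\Big(\frac{(1+t)\log^qN}N\Big)^{\frac12}.\]

\item \emph{Tagged particle.} In the Newtonian setting of Proposition~\ref{prop:speed}(ii), estimate~\eqref{eq:diff} shows that $|V^1_t|^2$ is frozen for $t\ll N/\log^qN$. This remains true if the initial law of particle $1$ is replaced by any law with bounded density relative to $\mu_\circ$. So, with a velocity diffusion as in~\cite{DLB} or a much weaker one, thermalization in the fully interacting system cannot occur earlier than predicted, up to logarithms.

\item \emph{Attractive interactions.} Let $W$ be a softened gravitational potential, or $W=-\cos x$. Given a probability density $g_0$ of finite energy, let $\mu_\circ$ minimize $\Ec$ on $\{g:g\prec g_0\}$. Then $\Ac(\mu_\circ)$ consists of minimizers of the same problem. The particles thus stay near these ground states on the time ranges of Proposition~\ref{prop:speed}, under the assumptions stated there.

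\item \emph{Non-stationary data.} Let $M$ be a mean-field Gibbs state with $\|\mu_\circ\|_{L^\infty}<\|M\|_{L^\infty}$. Then $M\notin\Ac(\mu_\circ)$. On the same time ranges, the system stays away from $M$, whatever instabilities it goes through.
\end{enumerate}

\subsection*{Notation}
\begin{enumerate}[---]
\item Constants $C$, and those implied by $\lesssim$, never depend on $N,\nu,T,m$.
\item We write $\langle\mu,\varphi\rangle=\int\varphi\,\ddr\mu$ and $\|Y\|_p=\E[|Y|^p]^{1/p}$.
\item $H(P|Q)$ is the relative entropy, and $\Ent(Y)$ is the Shannon entropy of a discrete random variable~$Y$.
\end{enumerate}

\subsection*{Plan of the paper}
Section~\ref{sec:prel} collects facts on entropy, test particles and energy, and proves Proposition~\ref{prop:speed}. In Section~\ref{sec:main} we construct the code and prove Theorems~\ref{th:chaos}, \ref{th:casimir} and~\ref{th:stable}. The extensions are proved in Section~\ref{sec:ext}.

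\section{Preliminary}\label{sec:prel}

\subsection{Entropy inequalities}
Besides Pinsker's inequality, we use the following standard facts. For a function $\Psi$ bounded from below and an event $B$,
\begin{equation}\label{eq:DV}
\int\Psi\,\ddr P\le H(P|Q)+\log\int e^\Psi\ddr Q,\qquad P(B)\le\frac{H(P|Q)+\log2}{\log(1/Q(B))}.
\end{equation}
If $P$ is an exchangeable law of $N$ variables, with marginals $P^m$, superadditivity gives
\begin{equation}\label{eq:super}
H(P^m|Q^{\otimes m})\le\tfrac{2m}NH(P|Q^{\otimes N}).
\end{equation}
If $Y$ is the centered average of $N$ independent variables with values in $[-1,1]$, Hoeffding's lemma gives
\begin{equation}\label{eq:hoeff}
\Pb(Y>\zeta)\le e^{-N\zeta^2/2},\qquad\E e^{NY^2/4}\le\sqrt2.
\end{equation}
Finally, for an integer-valued variable $Y$, comparison with the law proportional to $(1+|y|)^{-2}$ and Jensen's inequality give
\begin{equation}\label{eq:shannon}
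\Ent(Y)\lesssim\log(2+\E|Y|).
\end{equation}

\subsection{Test particles}
The next lemma contains all that we need about test particles. Its bounds do not depend on the field. Item~(iii) is a variant of the work identity of Bochkov--Kuzovlev and Jarzynski~\cite{BK,Jar}. It quantifies Gardner's observation~\cite{Gar} that stirring cannot extract energy from a monotone state.

\begin{lem}\label{lem:test}
Let $u$ be a deterministic field, bounded together with its space derivatives, and let $\mu_\circ$ be a probability density. Let $\Pi_t(z,\ddr z')$ be the transition kernel of~\eqref{eq:test} from time $0$ to time $t$, and let $f^u_t$ be the law at time $t$.
\begin{enumerate}[(i)]
\item For all $\varphi\ge0$, we have $\iint\varphi(z')\,\Pi_t(z,\ddr z')\,\ddr z\le e^{d\beta\nu t}\int\varphi$.
\item For all $0\le\varphi\le1$ and $\lambda\ge0$, we have $\langle f^u_t,\varphi\rangle\le\int(\mu_\circ-\lambda)_++\lambda e^{d\beta\nu t}\int\varphi$.
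\item Under~\eqref{eq:monotone}, the path functional $\Delta_t=e_\circ(Z_t)-e_\circ(Z_0)$ satisfies $\int e^{-\beta_\circ\Delta_t}\,\ddr P_u\le e^{d\beta\nu t}$.
\end{enumerate}
\end{lem}

\begin{proof}
The noise is additive and the drift is smooth and Lipschitz in $z$. So, for each Brownian path, $Z_0\mapsto Z_t$ is a diffeomorphism of $\Xd$, with Jacobian $\exp(-\nu\beta\int_0^t\triangle h(V))$. Since $0\le\triangle h\le d$, item~(i) follows. For~(ii), use $\mu_\circ\le(\mu_\circ-\lambda)_++\lambda$ and apply~(i).

For~(iii), set $G(a):=\int_a^\infty\Theta$. By~\eqref{eq:monotone}, we have $\Theta(y)\le\Theta(a)e^{-\beta_\circ(y-a)}$ for $y\ge a$, and the reverse inequality for $y\le a$. Integrating in $y$, we find $\beta_\circ G\le\Theta$ and, for all $a,a'\ge\min e_\circ$,
\[\Theta(a)\big(e^{-\beta_\circ(a'-a)}-1\big)\le\beta_\circ\big(G(a')-G(a)\big).\]
Take $a=e_\circ(z)$, $a'=e_\circ(z')$, and integrate against $\Pi_t(z,\ddr z')\,\ddr z$. By~(i),
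\[\int e^{-\beta_\circ\Delta_t}\,\ddr P_u-1\le(e^{d\beta\nu t}-1)\int\beta_\circ G(e_\circ)\le e^{d\beta\nu t}-1.\qedhere\]
\end{proof}

\subsection{Energy and speeds}
In the Hamiltonian case, It\^o's formula gives
\begin{equation}\label{eq:energy}
\Ec(\mu^N_t)=\Ec(\mu^N_0)+\nu\int_0^t\langle\mu^N_{t'},\triangle h\rangle\,\ddr t'+\frac1N\sum_{i=1}^NY^i_t,
\end{equation}
where
\[Y^i_t:=\sqrt{2\nu}\int_0^t\nabla h(V^i_{t'})\cdot\ddr B^i_{t'}-\nu\beta\int_0^t|\nabla h(V^i_{t'})|^2\,\ddr t'.\]
Both $\exp(\beta Y^i_t)$ and $\exp(\beta\sum_iY^i_t)$ are positive local martingales. Hence, for $p\ge1$ and $\zeta>0$,
\begin{equation}\label{eq:Y}
\E Y^i_t\le0,\qquad\|(Y^i_t)_+\|_p\lesssim p,\qquad\Pb\Big(\sup_{t\ge0}\frac1N\sum_iY^i_t>\zeta\Big)\le e^{-\beta N\zeta}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:speed}]
Item~(i) follows from $|\nabla h|\le c$.

For~(ii), let $U:=\frac N2\sum_{k\ne0}\hat W_k|\langle\mu^N,e^{-ik\cdot x}\rangle|^2\ge0$. The Gibbs measure $M^N=\mathcal Z^{-1}e^{-\beta U}\mu_\circ^{\otimes N}$ is invariant, its velocities are Gaussian, and $\mathcal Z\le1$. The initial law has density $\psi=\mathcal Ze^{\beta U}$ with respect to $M^N$. Choose $\theta>0$ with $\theta\beta\sum_{k\ne0}\hat W_k\le\frac14$. Jensen's inequality and~\eqref{eq:hoeff} give
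\[\int\psi^{1+\theta}\,\ddr M^N\le\int e^{\theta\beta U}\,\ddr\mu_\circ^{\otimes N}\le\sqrt2.\]
By H\"older's inequality and stationarity, $\|V^1_t\|_p$ is bounded by a constant times a Gaussian norm of order $p(1+\theta)/\theta$. Hence $\|V^1_t\|_p\lesssim\sqrt p$.

For~(iii), we first deduce from~\eqref{eq:energy} and~\eqref{eq:Y} that $\|\langle\mu^N_t,|v|^2\rangle\|_p\lesssim p$ for $t\le T$. The energy of particle~$1$ satisfies
\[\ddr\Big(\tfrac12|V^1_t|^2+A(X^1_t)+W\ast\mu^N_t(X^1_t)\Big)=\Big(d\nu-\frac1N\sum_j\nabla W(X^1_t-X^j_t)\cdot V^j_t\Big)\ddr t+\ddr Y^1_t.\]
The sum is bounded by $C\langle\mu^N_t,|v|\rangle$. Integrating in time, we get $\||V^1_t|^2\|_p\lesssim p(1+T)$, as claimed.
\end{proof}

\section{Proof of main results}\label{sec:main}

\subsection{The cost of conditioning}
Let $P$ be the law of the $N$ trajectories on $[0,T]$, and recall that $E_t=K\ast\mu^N_t$.

\begin{lem}\label{lem:identity}
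Let $\bar E$ be a code with $\Ent(\bar E)<\infty$ and $\int_0^T\E\|E_t-\bar E_t\|_{L^\infty}^2\,\ddr t<\infty$. Then
\begin{equation}\label{eq:identity}
\E\Big[H\big(P(\cdot|\bar E)\,\big|\,P_{\bar E}^{\otimes N}\big)\Big]=\Ent(\bar E)+\frac1{4\nu}\sum_{i=1}^N\int_0^T\E\big|(E_t-\bar E_t)(X^i_t)\big|^2\,\ddr t.
\end{equation}
\end{lem}

\begin{proof}
For a progressively measurable field $u$, set
\[L[u]:=\frac1{\sqrt{2\nu}}\sum_i\int_0^T(E_t-u_t)(X^i_t)\cdot\ddr B^i_t+\frac1{4\nu}\sum_i\int_0^T\big|(E_t-u_t)(X^i_t)\big|^2\,\ddr t.\]
Let $u$ be one of the values of $\bar E$, taken with probability $\pi_u>0$. This field is deterministic and bounded, so Girsanov's theorem gives $\ddr P/\ddr P_u^{\otimes N}=e^{L[u]}$. Since $\bar E$ is a function of the trajectories, the law $P(\cdot|\bar E=u)$ has density $\pi_u^{-1}\mathbf 1_{\{\bar E=u\}}e^{L[u]}$ with respect to $P_u^{\otimes N}$. Therefore
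\[\pi_u\,H\big(P(\cdot|\bar E=u)\,\big|\,P_u^{\otimes N}\big)=-\pi_u\log\pi_u+\E\big[\mathbf 1_{\{\bar E=u\}}L[u]\big].\]
If two integrands coincide on an event, their stochastic integrals coincide almost surely on that event. Thus $L[u]=L[\bar E]$ on $\{\bar E=u\}$. Summing over $u$, we see that the left-hand side of~\eqref{eq:identity} equals $\Ent(\bar E)+\E L[\bar E]$. The stochastic integral in $L[\bar E]$ has a progressively measurable, square-integrable integrand, so its mean is zero.
\end{proof}

\subsection{Time derivatives of the force}
To construct the code, we predict the force by a Taylor expansion of high order. Write~\eqref{eq:sys} as
\begin{equation}\label{eq:abstract}
\ddr Z^i_t=b(Z^i_t)\,\ddr t+J\big(E_t(X^i_t)\,\ddr t+\sqrt{2\nu}\,\ddr B^i_t\big),\qquad b:=(\nabla h,-\nu\beta\nabla h),\quad J\xi:=(0,\xi).
\end{equation}
Set $D:=J^*\nabla=\nabla_v$ and $w:=1+|\nabla h|$. The generator of the system is
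\[\Lc=\sum_{i=1}^N\Big(b(z_i)\cdot\nabla_i+\frac1N\sum_{l=1}^NK(x_i,x_l)\cdot D_i+\nu D_i\cdot D_i\Big).\]
For a function $g$ of any number of variables, define pointwise
\[[g]_n:=\sum_{\alpha_1,\ldots,\alpha_n}|\partial_{\alpha_1}\cdots\partial_{\alpha_n}g|,\]
where each index runs over all scalar coordinates. These quantities obey the Leibniz inequality $[gg']_n\le\sum_l\binom nl[g]_l[g']_{n-l}$. Moreover, if the map $\sigma$ replaces one particle variable by another, the chain rule gives $[g\circ\sigma]_n\le[g]_n\circ\sigma$.

Fix an integer $r\ge1$. Choose $\rho\ge1$ such that all scalar components of $b$ and $K$ satisfy
\begin{equation}\label{eq:rho}
[b]_n\le\rho^{n+1}w,\qquad[K]_n\le\rho^{n+1},\qquad0\le n\le2r+d.
\end{equation}
Set $S:=S_{T,2r}\ge1$, which we assume to be finite, and $\Gamma:=3r^4\rho^2$.

\begin{lem}\label{lem:deriv}
Let $g_0:\Xd\to\mathbb C$ be smooth, with $[g_0]_n\le\rho^{n+1}$ for $n\le2r$. Then $\Phi_j:=\Lc^j\langle\mu^N,g_0\rangle$ is a function of the empirical measure. Its value $\Phi_j(t)$ at time $t\le T$ satisfies
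\begin{align}
\E|\Phi_j(t)|^2&\le2r\rho^2(\Gamma S)^{2j},&&0\le j\le r,\label{eq:Phi}\\
\sum_{i=1}^N\E|D_i\Phi_j(t)|^2&\le N^{-1}r^4\rho^4(\Gamma S)^{2j},&&0\le j<r.\label{eq:DPhi}
\end{align}
\end{lem}

\begin{proof}
We first bound the kernels of the $\Phi_j$, and then take expectations.

\step1 Kernels.\\
Direct differentiation shows that $\Phi_j=\langle(\mu^N)^{\otimes(j+1)},g_j\rangle$, where the functions $g_j(z_0,\ldots,z_j)$ are given by
\begin{multline}\label{eq:rec}
g_{j+1}=\sum_{a=0}^j\big(b(z_a)+JK(x_a,x_{j+1})\big)\cdot\nabla_ag_j\\
+\nu\sum_{a=0}^jD_a\cdot D_ag_j+\frac\nu N\sum_{0\le a\ne a'\le j}(D_a\cdot D_{a'}g_j)\circ\sigma_{a,a'},
\end{multline}
and where $\sigma_{a,a'}$ replaces $z_{a'}$ by $z_a$. Let $w_j:=\max_{a\le j}w(z_a)$. We claim that
\begin{equation}\label{eq:gj}
[g_j]_n\le\rho\,(\Gamma w_j)^j\big((j+1)\rho\big)^n,\qquad0\le j\le r,\quad0\le n\le2(r-j).
\end{equation}
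This holds for $j=0$. Assume it for some $j<r$, and let $n\le2(r-j-1)$. By~\eqref{eq:rho} and the Leibniz inequality, the first sum in~\eqref{eq:rec} contributes to $[g_{j+1}]_n$ at most
\[\sum_{l=0}^n\binom nl\,2\rho^{l+1}w_j\,[g_j]_{n-l+1}\le2(j+1)\rho^2w_j\cdot\rho(\Gamma w_j)^j\big((j+2)\rho\big)^n.\]
The other two sums have $(j+1)^2$ terms in total. Since $\nu\le1$ and $w_j\circ\sigma_{a,a'}\le w_j$, they contribute at most
\[(j+1)^4\rho^2\cdot\rho(\Gamma w_j)^j\big((j+1)\rho\big)^n.\]
As $2(j+1)\rho^2+(j+1)^4\rho^2\le\Gamma$ and $1\le w_j\le w_{j+1}$, the claim follows for $j+1$.

\step2 Expectations.\\
By exchangeability, we have for $j\le r$,
\[\E\big\langle(\mu^N_t)^{\otimes(j+1)},w_j^{2j}\big\rangle\le(j+1)\,\E\big[w(Z^1_t)^{2j}\big]\le(j+1)S^{2j}.\]
With~\eqref{eq:gj} for $n=0$, this gives~\eqref{eq:Phi}. Next, $D_i\Phi_j=\frac1N\sum_{a=0}^j\langle(\mu^N)^{\otimes j},D_ag_j|_{z_a=Z^i}\rangle$, so the Cauchy--Schwarz inequality yields
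\[\sum_{i=1}^N|D_i\Phi_j|^2\le\frac{j+1}N\big\langle(\mu^N)^{\otimes(j+1)},[g_j]_1^2\big\rangle.\]
With~\eqref{eq:gj} for $n=1$ and with $j+1\le r$, this gives~\eqref{eq:DPhi}.
\end{proof}

\subsection{Construction of the code}
We keep $r,\rho,S,\Gamma$ as above and set
\[\eta:=(\nu/N)^{\frac12},\qquad\kappa:=\eta^{-\frac1r},\qquad R:=r\rho\kappa.\]

\begin{prop}\label{prop:code}
There is a code $\bar E$ such that, with constants depending only on $d$,
\begin{equation}\label{eq:code}
\sup_{t\le T}\E\|E_t-\bar E_t\|_{L^\infty}^2\lesssim R^{2d+4}\,\frac\nu N,\qquad\Ent(\bar E)\lesssim R^{d+6}(1+T)\,S\log\Big(\frac N\nu\Big).
\end{equation}
\end{prop}

\begin{proof}
We truncate in Fourier space, expand in time, and round the coefficients.

\step1 Fourier truncation.\\
Write $K(x,y)=\sum_{k\in\Z^d}e^{ik\cdot x}K_k(y)$, so that $E_t(x)=\sum_ke^{ik\cdot x}\langle\mu^N_t,K_k\rangle$. Integrating by parts $r+d+1$ times and using~\eqref{eq:rho}, we get $|K_k|\lesssim\rho(\rho/|k|_\infty)^{r+d+1}$ for $k\ne0$. With $M:=\lceil\kappa\rho\rceil$, this gives
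\begin{equation}\label{eq:tail}
\sum_{|k|_\infty>M}\|K_k\|_{L^\infty}\lesssim\rho^{d+1}(\rho/M)^{r+1}\le\rho^{d+1}\eta.
\end{equation}
There remain $O((\kappa\rho)^d)$ modes. Lemma~\ref{lem:deriv} applies to each component of $K_k$, and we set $\Phi_{k,j}:=\Lc^j\langle\mu^N,K_k\rangle$.

\step2 Expansion in time.\\
Let $\tau:=(\kappa\Gamma S)^{-1}\le1$ and $t_n:=n\tau$. Fix $t\in[t_n,t_{n+1})\cap[0,T]$, and apply It\^o's formula to
\[t'\mapsto\sum_{j<r}\frac{(t-t')^j}{j!}\Phi_{k,j}(t')\qquad\text{on $[t_n,t]$.}\]
The drift terms telescope, and we obtain
\begin{multline*}
\langle\mu^N_t,K_k\rangle-\sum_{j<r}\frac{(t-t_n)^j}{j!}\Phi_{k,j}(t_n)=\int_{t_n}^t\frac{(t-t')^{r-1}}{(r-1)!}\Phi_{k,r}(t')\,\ddr t'\\
+\sqrt{2\nu}\sum_{j<r}\sum_{i=1}^N\int_{t_n}^t\frac{(t-t')^j}{j!}D_i\Phi_{k,j}(t')\,\ddr B^i_{t'}.
\end{multline*}
By~\eqref{eq:Phi}, the first term on the right has $L^2(\Pb)$ norm $\lesssim\sqrt r\rho(\tau\Gamma S)^r=\sqrt r\rho\eta$. By~\eqref{eq:DPhi} and It\^o's isometry, the second has norm
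\[\lesssim(\nu\tau/N)^{\frac12}r^2\rho^2\sum_{j<r}\frac{(\tau\Gamma S)^j}{j!}\lesssim r^2\rho^2\eta.\]
Setting $\gamma_{n,k,j}:=\tau^j\Phi_{k,j}(t_n)/j!\in\mathbb C^d$, we have thus shown
\begin{equation}\label{eq:taylor}
\Big\|\langle\mu^N_t,K_k\rangle-\sum_{j<r}\gamma_{n,k,j}\Big(\frac{t-t_n}\tau\Big)^j\Big\|_2\lesssim r^2\rho^2\eta.
\end{equation}

\step3 Rounding.\\
Let $\bar\gamma_{n,k,j}$ be obtained by rounding down to $\eta\Z$ the real and imaginary parts of each component of $\gamma_{n,k,j}$. For $t\in[t_n,t_{n+1})\cap[0,T]$, define
\[\bar E_t(x):=\operatorname{Re}\sum_{|k|_\infty\le M}e^{ik\cdot x}\sum_{j<r}\bar\gamma_{n,k,j}\Big(\frac{t-t_n}\tau\Big)^j.\]
On this time interval, $\bar E$ is a function of $\mu^N_{t_n}$. On $[0,T]$, it is determined by finitely many integers. It is therefore a code. Rounding adds an error $O(r\eta)$ per mode, so~\eqref{eq:tail} and~\eqref{eq:taylor} give
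\[\E\big[\|E_t-\bar E_t\|_{L^\infty}^2\big]^{\frac12}\lesssim\rho^{d+1}\eta+(\kappa\rho)^dr^2\rho^2\eta\lesssim R^{d+2}\eta.\]
The number of integers that determine $\bar E$ is
\[\lesssim(1+T/\tau)(\kappa\rho)^dr\lesssim R^{d+5}(1+T)S.\]
By~\eqref{eq:Phi}, each has mean absolute value $\lesssim r\rho/\eta$. By~\eqref{eq:shannon}, each thus has entropy $\lesssim R\log(N/\nu)$. Subadditivity of the Shannon entropy gives the second bound in~\eqref{eq:code}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:chaos}}
For $c<\infty$ we have $\nabla h(v)=c\,\omega(v/c)$, where $\omega(v)=v/\sqrt{1+v\cdot v}$ is bounded and holomorphic in a complex strip. Hence $|\nabla^{n+1}h|\le C^nn!$ for $n\ge1$, uniformly in $c\in[1,\infty]$. Together with~\eqref{eq:gevrey}, this shows that~\eqref{eq:rho} holds with $\rho=Cr^s$.

Choose $r:=\lceil\log(N/\nu)\rceil$. Then $\kappa\le\sqrt e$, $R\lesssim r^{1+s}$, and $S\le\sqrt{2r}\,S_T$. Let $\bar E$ be the code of Proposition~\ref{prop:code}. It satisfies~\eqref{eq:close}. Inserting~\eqref{eq:code} into~\eqref{eq:identity}, we find
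\begin{equation}\label{eq:total}
\E\Big[H\big(P(\cdot|\bar E)\,\big|\,P_{\bar E}^{\otimes N}\big)\Big]\lesssim R^{2d+6}(1+T)\,S\log\Big(\frac N\nu\Big)\lesssim N\e.
\end{equation}
The code is a symmetric function of the trajectories, so $P(\cdot|\bar E)$ is exchangeable. Item~(i) then follows from~\eqref{eq:super}.

Given $\bar E$, the measure $f_t$ is deterministic. Apply~\eqref{eq:DV} to the laws $P(\cdot|\bar E)$ and $P_{\bar E}^{\otimes N}$, with $\Psi=\frac N4\langle\mu^N_t-f_t,\varphi\rangle^2$. By~\eqref{eq:hoeff} and~\eqref{eq:total}, we get $\E|\langle\mu^N_t-f_t,\varphi\rangle|^2\lesssim\e$. Since $\sum_k\|K_k\|_{L^\infty}\lesssim1$, this implies $\E\|K\ast(\mu^N_t-f_t)\|_{L^\infty}^2\lesssim\e$. Combined with~\eqref{eq:close}, it proves~\eqref{eq:selfc}.

If $K$ is only $C^\infty$, we keep $r$ fixed instead. Then $\rho$ is a constant and $R^{2d+6}\le C_r(N/\nu)^{(d+3)/r}$. Taking $r$ large and $p=2r$ gives the version of Theorem~\ref{th:chaos} stated in Remark~\ref{rem:smooth}. The next two proofs use the Gevrey assumption only through~\eqref{eq:chaos}, so they also cover the rest of that remark.\qed

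\subsection{Proof of Theorem~\ref{th:casimir}}
We reduce the statement to finitely many constraints, check these, and conclude by continuity in time. Write $\Ac=\Ac(\mu_\circ)$ and $\Ac_\circ=\Ac_\circ(\mu_\circ)$.

\step1 Reduction.\\
For $\lambda\ge0$ and $\varphi\in C^\infty_c(\Xd;[0,1])$, consider the weakly continuous functional
\[I_{\varphi,\lambda}(\mu):=\langle\mu,\varphi\rangle-\lambda\int\varphi-\int(\mu_\circ-\lambda)_+.\]
The supremum over $\varphi$ of $\langle\mu,\varphi\rangle-\lambda\int\varphi$ is the total mass of $(\mu-\lambda\,\ddr z)_+$. If $I_{\varphi,\lambda}(\mu)\le0$ for all $\varphi,\lambda$, then letting $\lambda\uparrow\infty$ shows that $\mu$ has no singular part. These conditions are therefore equivalent to $\mu\prec\mu_\circ$.

The energy is lower semicontinuous and its sublevel sets are compact, so $\Ac$ is compact. Fix $\theta>0$. By the finite intersection property, there are $\zeta>0$ and a finite set $\mathcal F$ of pairs $(\varphi,\lambda)$ such that, for all $\mu\in\Pc(\Xd)$,
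\begin{equation}\label{eq:finite}
\Ec(\mu)\le\Ec(\mu_\circ)+\zeta\quad\text{and}\quad\max_{\mathcal F}I_{\varphi,\lambda}(\mu)\le\zeta\qquad\Longrightarrow\qquad\dist(\mu,\Ac)<\theta.
\end{equation}

\step2 With probability tending to $1$, the hypotheses of~\eqref{eq:finite} hold for $\mu^N_t$ at all times $t\le T$.\\
For the energy, this follows from~\eqref{eq:energy}, \eqref{eq:Y}, the condition $\nu T\to0$, and the law of large numbers at time~$0$.

Fix $(\varphi,\lambda)\in\mathcal F$. By It\^o's formula, $t\mapsto\langle\mu^N_t,\varphi\rangle$ is the sum of a function with Lipschitz constant $C_\varphi$ and of a martingale with bracket $O(\nu T/N)$. By Doob's inequality, the martingale tends to zero in probability, uniformly on $[0,T]$. It is thus enough to show that $I_{\varphi,\lambda}(\mu^N_t)\le\zeta/2$ on a grid of mesh $\zeta/(4C_\varphi)$. As $\e\to0$, this grid has $O(N)$ points.

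By Lemma~\ref{lem:test}(ii), for $N$ large we have $I_{\varphi,\lambda}(f_t)\le\zeta/4$ for all $t\le T$, whatever the value of $\bar E$. Let $B$ be the event that $\langle\mu^N_t-f_t,\varphi\rangle>\zeta/4$ at some point of the grid. For each fixed value of $\bar E$, hence of $f$, estimate~\eqref{eq:hoeff} gives $P_{\bar E}^{\otimes N}(B)\le CNe^{-N\zeta^2/32}$. The second inequality in~\eqref{eq:DV} and~\eqref{eq:chaos} with $m=N$ then yield $\Pb(B)\lesssim_\zeta\e+N^{-1}\to0$.

\step3 Connectedness.\\
We have shown that $\sup_{t\le T}\dist(\mu^N_t,\Ac)\to0$ in probability. In a compact metric space, a connected component is the intersection of the sets that contain it and are both open and closed. So, given $\theta>0$, we can split $\Ac$ into disjoint compact sets $\Ac'$ and $\Ac''$, where $\Ac'$ contains $\Ac_\circ$ and lies within distance $\theta$ of it. These two sets are at positive distance from each other. The path $t\mapsto\mu^N_t$ is continuous and $\mu^N_0\to\mu_\circ\in\Ac'$. Hence $\sup_{t\le T}\dist(\mu^N_t,\Ac')\to0$ in probability, which proves~\eqref{eq:casimir}.

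If $\mu_\circ$ is a strict local minimizer, it is isolated in $\Ac$, and so $\Ac_\circ=\{\mu_\circ\}$.\qed

\subsection{Proof of Theorem~\ref{th:stable}}
Test particles whose energies diffuse must gain energy on average, by Lemma~\ref{lem:test}(iii). The real particles cannot, since their total energy is almost conserved. Theorem~\ref{th:chaos} bounds the discrepancy between the two. Set
\[H_1:=H\big(\Law(Z^1_{[0,T]}|\bar E)\,\big|\,P_{\bar E}\big),\qquad\text{so that}\quad\E H_1\lesssim\e.\]

\step1 Proof of~(i).\\
For any $\mu\in\Pc(\Xd)$ of finite energy,
\[\Ec(\mu)=\Ec(\mu_\circ)+\langle\mu-\mu_\circ,e_\circ\rangle+\frac12\sum_{k\ne0}\hat W_k|\langle\mu-\mu_\circ,e^{-ik\cdot x}\rangle|^2.\]
The last term is nonnegative, and for $\mu=\mu^N_0$ its expectation is $O(N^{-1})$. By~\eqref{eq:energy}, \eqref{eq:Y} and exchangeability, we deduce
\begin{equation}\label{eq:mean}
\E\Delta_t=\E\langle\mu^N_t-\mu^N_0,e_\circ\rangle\le CN^{-1}+d\nu t.
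\end{equation}
Next, apply~\eqref{eq:DV} conditionally on $\bar E$, with $\Psi=\log(\frac12(1+e^{-\beta_\circ\Delta_t}))$. Lemma~\ref{lem:test}(iii) gives
\begin{equation}\label{eq:log}
\E\log\Big(\frac{1+e^{-\beta_\circ\Delta_t}}2\Big)\le\E H_1+d\beta\nu t.
\end{equation}
Adding $\beta_\circ/2$ times~\eqref{eq:mean} to~\eqref{eq:log}, we obtain
\[\E\log\cosh\big(\tfrac12\beta_\circ\Delta_t\big)\lesssim\e+\nu T.\]
As $\log\cosh y\gtrsim y^2\wedge|y|$, this proves~\eqref{eq:diff}.

\step2 Proof of~(ii).\\
We first transfer~\eqref{eq:diff} to test particles. Let $\chi:=|\Delta_t|^2\wedge1$. Since $e^{-\chi}\le1-\chi/2$, inequality~\eqref{eq:DV} with $\Psi=-\chi$ gives $\int\chi\,\ddr P_{\bar E}\le2\E[\chi|\bar E]+2H_1$. Hence
\begin{equation}\label{eq:chi}
\E\int\chi\,\ddr P_{\bar E}\lesssim\e+\nu T.
\end{equation}
By~\eqref{eq:ell} and the monotonicity of $\Theta$, we have for all $z,z'\in\Xd$,
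\[\mu_\circ(z)\le\mu_\circ(z')+\ell(e_\circ(z))\,\mu_\circ(z)\,\big(|e_\circ(z')-e_\circ(z)|\wedge1\big).\]
Given a Borel set $B\subset\Xd$, integrate this against $\mathbf 1_B(z')\,\Pi_t(z,\ddr z')\,\ddr z$, where $\Pi_t$ is the kernel associated with~$\bar E$. Lemma~\ref{lem:test}(i) and the Cauchy--Schwarz inequality yield
\[f_t(B)\le e^{d\beta\nu t}\mu_\circ(B)+\Big(\int\ell(e_\circ)^2\mu_\circ\Big)^{\frac12}\Big(\int\chi\,\ddr P_{\bar E}\Big)^{\frac12}.\]
Taking the supremum over $B$ and using~\eqref{eq:chi} and $\nu T\le1$, we get $\E\|f_t-\mu_\circ\|_{L^1}\lesssim(\e+\nu T)^{1/2}$. Finally,
\[\|F^{N,m}_t-\mu_\circ^{\otimes m}\|_{L^1}\le\E\big\|\Law(Z^1_t,\ldots,Z^m_t|\bar E)-f_t^{\otimes m}\big\|_{L^1}+m\,\E\|f_t-\mu_\circ\|_{L^1}.\]
The first term on the right is $O(\sqrt{m\e})$ by Pinsker's inequality and~\eqref{eq:chaos}. This proves~\eqref{eq:poc}.\qed

\section{Proof of the extensions}\label{sec:ext}

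\subsection{Proof of Theorem~\ref{th:vortex}}
System~\eqref{eq:vortex} has the form~\eqref{eq:abstract} with $b=0$, $J=\operatorname{Id}$, $D=\nabla$ and $w=1$. Lemmas~\ref{lem:identity} and~\ref{lem:deriv} and Proposition~\ref{prop:code} use only this form and~\eqref{eq:rho}. Theorem~\ref{th:chaos} therefore holds with $S_T=1$.

Here $k\cdot K_k=0$, hence $k\cdot\gamma_{n,k,j}=0$. After rounding, we project $\bar\gamma_{n,k,j}$ onto $k^\bot$. This increases neither the rounding error nor the entropy, and it makes $\bar E$ divergence-free. The flow of a test particle then preserves area, so Lemma~\ref{lem:test}(i)--(ii) hold without the exponential factor.

The Hamiltonian part of the dynamics conserves $\Ec(\mu^N_t)$. By It\^o's formula, $\Ec(\mu^N_t)-\Ec(\mu^N_0)$ is thus the sum of a term $O(\nu T)$ and of a martingale with bracket $O(\nu T/N)$. Moreover, $\Ec$ is continuous on the compact space $\Pc(\T^2)$. The proof of Theorem~\ref{th:casimir} now applies with the constraint $|\Ec(\mu)-\Ec(\mu_\circ)|\le\zeta$ in~\eqref{eq:finite}.\qed

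\subsection{Proof of Theorem~\ref{th:det}}
Let $\tilde Z$ be the deterministic system. Let $Z$ solve~\eqref{eq:sys} with the same initial data and with an auxiliary $\nu\le1/T$. By Proposition~\ref{prop:speed}, the noisy system satisfies $S_T\lesssim T^{1/2}$. The Hamiltonian vector field is Lipschitz, uniformly in $N$, for the norm $(\frac1N\sum_i|z_i|^2)^{1/2}$. Gronwall's inequality thus gives a constant $C_1\ge1$ such that
\[\E\sup_{t\le T}\frac1N\sum_{i=1}^N|Z^i_t-\tilde Z^i_t|^2\le C_1\nu e^{C_1T}.\]
Choose $\nu:=N^{-1}e^{-C_1T}$. The distance between the two empirical measures then tends to zero in probability, uniformly on $[0,T]$. For $T=N^{1/(q+2)}$, we have $\log(N/\nu)\lesssim T$. Hence $\e\lesssim T^{q+3/2}/N\to0$, and also $\nu T\to0$. It remains to apply Theorem~\ref{th:casimir} to $Z$.\qed

\subsection{Proof of Proposition~\ref{prop:rough}}
Solutions are understood in the weak sense, and they are unique in law by Girsanov's theorem. Let $Q$ be the law of the system in which every particle is driven by $\tilde E$ instead of $E$. Then
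\[H(P|Q)=\frac1{4\nu}\sum_{i=1}^N\int_0^T\E\big|(E_t-\tilde E_t)(X^i_t)\big|^2\,\ddr t.\]
Fix $i$ and $t$, and set $\xi_j:=K(X^i_t,X^j_t)$. We have $(E_t-\tilde E_t)(X^i_t)=\frac1N\sum_j\varsigma_j\xi_j$, where $\varsigma_j=1$ for $j\le N/2$ and $\varsigma_j=-1$ otherwise. Under $P$, the variables $(\xi_j)_{j\ne i}$ are exchangeable, and $|\sum_{j\ne i}\varsigma_j|=1$. So, for any distinct $l,l'\ne i$,
\[\E\Big|\sum_{j\ne i}\varsigma_j\xi_j\Big|^2=(N-1)\,\E|\xi_l|^2-(N-2)\,\E[\xi_l\cdot\xi_{l'}]\le2N\sup|K|^2.\]
It follows that $H(P|Q)\lesssim\nu^{-1}T\sup|K|^2$.

Under $Q$, the second half of the system is autonomous, and the first half has law $P_{\tilde E}^{\otimes N/2}$ given $\mathcal G$. Under $P$, the first half is exchangeable given $\mathcal G$. The chain rule for relative entropy and~\eqref{eq:super} conclude the proof.\qed

\end{document}
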